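\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\hfill$\Box$\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\G}{\mathcal G}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\inte}{int}

\begin{document}
\title{The exact constant in the stability of Hudson's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider pure states of one bosonic mode whose Wigner function has a negative part of integral at most $\e$. For $\e=0$ such a state is Gaussian, by Hudson's theorem. We prove that, as $\e\to0$, the largest possible squared trace distance from such a state to the pure Gaussian states is asymptotic to $\kappa/\log(1/\e)$. Here $\kappa=v/(9\sqrt3)$ and $v$ is the volume of the regular ideal hyperbolic tetrahedron. No bound on the energy is assumed. The lower bound is given by explicit states. For the upper bound we show that the logarithm of an almost non-negative Wigner function solves, in the limit, a Monge--Amp\`ere equation. We also find the shape in phase space, a triangle, which all asymptotically extremal states share.
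\end{abstract}

\noindent{\bf Short title:} Exact stability in Hudson's theorem

\section{Introduction}

Let $\psi\in L_2(\R)$, $\|\psi\|=1$, be a pure state of one bosonic mode, and let
$$
W_\psi(x,p)=\frac1\pi\int\psi(x+y)\,\overline{\psi(x-y)}\,e^{-2ipy}\,dy
$$
be its Wigner function. This function is real, continuous and bounded by $1/\pi$. It plays the role of a joint density of position and momentum, but it may take negative values. Denote by $W_\psi^\pm$ its positive and negative parts, and define the {\it negativity}
$$
N(\psi)=\int_{\R^2}W_\psi^-\ \in[0,\infty].
$$
Let $\G$ be the set of pure Gaussian states, i.e.\ of unit vectors that are exponentials of complex quadratic polynomials. The trace distance from $\psi$ to $\G$ is
$$
d(\psi)=\inf_{g\in\G}\big(1-|\langle\psi,g\rangle|^2\big)^{1/2}.
$$
For every affine map $A$ of $\R^2$ with determinant 1 there is a unitary operator $U$, called a {\it Gaussian unitary}, such that $W_{U\psi}=W_\psi\circ A^{-1}$. These operators act transitively on $\G$ up to phase, and they preserve $N$ and $d$.

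Hudson (1974) proved that $N(\psi)=0$ if and only if $\psi\in\G$ (cf.\ also Gr\"ochenig (2001), Section 4.4). The problem that we study is the stability of this characterization, that is, the behaviour of the modulus
$$
\omega(\e)=\sup\{d(\psi):\ N(\psi)\le\e\},\qquad \e\to0 .
$$

Negativity is a standard measure of non-classicality (Kenfack and \.Zyczkowski (2004), Albarelli, Genoni, Paris and Ferraro (2018)), and circuits in which it is absent can be simulated classically (Mari and Eisert (2012)). Hudson's theorem says that for pure states it is enough to be non-Gaussian in order to possess this resource. The modulus $\omega$ says how much of the resource is guaranteed.

Hudson's theorem was extended to several modes by Soto and Claverie (1983) and to systems of odd finite dimension by Gross (2006). In finite dimension a robust version is due to Gross, Nezami and Walter (2021): the squared distance to the stabilizer states is at most a constant times the negativity. For continuous variables, Mandilara, Karpov and Cerf (2009) bounded the non-Gaussianity of mixed states whose Wigner function is exactly non-negative. Girardi et al.\ (2025) and Bri\"et, Castro-Silva, Walter and Witteveen (2026) proved robust versions of a different characterization of Gaussian states, by rotation invariance of tensor powers. The work closest to ours is that of Arnhem, Crescimanna, Patera and De Bi\`evre (2026). They studied Gaussian states perturbed by a cubic phase and showed that a weak perturbation creates very little negativity. Their results concern one family of states. We have not found in the literature a determination of the asymptotics of $\omega$.

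We will show that
\begin{equation}\label{main}
\omega^2(\e)=\frac{\kappa+o(1)}{\log(1/\e)},\qquad
\kappa=\frac{v}{9\sqrt3}=0.0651\ldots,
\end{equation}
where
$$
v=\sum_{k\ge1}\frac{\sin(k\pi/3)}{k^2}=1.0149\ldots
$$
is the volume of the regular ideal tetrahedron in hyperbolic space (Milnor (1982)). So we obtain the exact constant as well as the order. The cubic phase states turn out to miss this constant by a factor larger than nine.

The main difficulty lies in the upper bound. Hudson's proof uses the absence of zeros of an entire function attached to $\psi$. Its quantitative form, in the manner of the work of Sapogov (1951) on Cram\'er's theorem, leads to a logarithmic rate but loses in the constant. We apply it simultaneously to all squeezed Gaussian windows. This shows that $-\log W_\psi$, suitably rescaled, converges in the large deviation sense to a convex solution of $\det D^2I=1$, down to the level where the negative part becomes visible. The distance $d(\psi)$ is determined by the third derivatives of $I$ at its minimum, and these are largest when the domain of $I$ is a triangle.

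Finally, we indicate the origin of the tools. The relation between holomorphic functions and the equation $\det D^2I=1$ goes back to J\"orgens (1954). Other third order estimates for this equation can be found in Calabi (1958) and Santiago Arellano (2026). The solution on a triangle is known from the dimer model (Kenyon, Okounkov and Sheffield (2006)) and from hyperbolic geometry (Bobenko, Pinkall and Springborn (2015)). Our comparison with it adapts the count of nodal domains by which Finn and Osserman (1964) compared minimal graphs with Scherk's surface. Our extremal states are modelled on the semiclassical behaviour of the quantum dilogarithm (Faddeev and Kashaev (1994), Andersen and Kashaev (2014)), although no property of that function is used.

Throughout the paper $K$ and $c$ are positive constants whose values may change from line to line.

\section{The extremal state and its Wigner function}

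The Clausen function $\Cl(x)=\sum_{k\ge1}k^{-2}\sin kx$ is continuous, odd and $2\pi$-periodic, with $\Cl'(x)=-\log|2\sin(x/2)|$. It increases on $[-\pi/3,\pi/3]$ and decreases on $[\pi/3,5\pi/3]$, and its maximum is $\Cl(\pi/3)=v$. Our state will be close to $\exp(\Cl(x)/\hbar)$, where $\hbar>0$ is a small parameter. The singularity of $\Cl$ at $0$ will be resolved by a Gamma function.

In the strip $|\re z|<2\pi$ define the holomorphic functions
$$
R(z)=-\int_0^z\log\frac{2\sin(t/2)}{t}\,dt,\qquad
\Psi(z)=\frac{\sqrt{2\pi}\;\hbar^{-z/\hbar}\,e^{R(z)/\hbar}}{\Gamma(1/2+z/\hbar)} .
$$
Both are real on the real axis. Off the negative half-axis put $C(z)=R(z)+z-z\log z$. This is the analytic continuation of $\Cl$ from $(0,2\pi)$. For $s\ge0$ set
$$
U(a,s)=\sum_{k\ge1}e^{-ks}\frac{\sin ka}{k^2}+\frac{(\pi-a)s}{2}.
$$

\begin{proposition}\label{p1}
There is an absolute constant $K$ such that
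\begin{equation}\label{glob}
|\Psi(a+is)|\le K\exp\big(U(a,|s|)/\hbar\big),\qquad |a|<2\pi,\ s\in\R .
\end{equation}
Moreover, uniformly on compact subsets of the strip $0<\re z<2\pi$,
\begin{equation}\label{wkb}
\Psi(z)=e^{C(z)/\hbar}(1+O(\hbar)),\qquad \hbar\to0 .
\end{equation}
\end{proposition}

\begin{proof}
For $\im z>0$ we have $2\sin(z/2)=ie^{-iz/2}(1-e^{iz})$. Hence $C'(z)=-i(\pi-z)/2+\sum_k e^{ikz}/k$. Integrating from $0$ and taking real parts, we get $\re C(a\pm is)=U(a,s)$ for $s>0$.

Stirling's formula $\Gamma(1/2+w)=\sqrt{2\pi}\,e^{w\log w-w}(1+O(1/|w|))$, applied with $w=z/\hbar$, gives (\ref{wkb}). It also shows that $|\Gamma(1/2+w)e^{w-w\log w}|$ is bounded above and below on $\re w\ge0$. If $\re w<0<\im w$, then $\log(-w)=\log w-i\pi$, and the reflection formula yields
$$
\frac1{|\Gamma(1/2+w)|}=\frac{|\Gamma(1/2-w)\cos\pi w|}{\pi}
\le K\big|e^{w-w\log(-w)}\big|e^{\pi\im w}=K\big|e^{w-w\log w}\big| .
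$$
Thus $|\Psi|\le Ke^{\re C/\hbar}$ in the upper half of the strip. Symmetry and continuity give (\ref{glob}).
\end{proof}

Fix $0<\eta<1/2$. Choose $0<\delta<1/2$ such that
\begin{equation}\label{delta}
|\Cl(a)-\Cl(b)|\le\eta\quad\mbox{whenever } |a-b|\le2\delta .
\end{equation}
Let $\chi:\R\to[0,1]$ be a smooth function supported in $[-\pi/3,5\pi/3]$ and equal to 1 on $[-\pi/3+\delta,5\pi/3-\delta]$. Define
$$
\varphi=\chi\Psi,\qquad \psi_\hbar(t)=\hbar^{1/4}\varphi(\sqrt\hbar\,t)/\|\varphi\| .
$$
Then
\begin{equation}\label{WG}
W_{\psi_\hbar}\Big(\frac x{\sqrt\hbar},\frac p{\sqrt\hbar}\Big)=\frac{G(x,p)}{\pi\|\varphi\|^2},\qquad
G(x,p)=\int\varphi(x+y)\varphi(x-y)e^{-2ipy/\hbar}dy .
\end{equation}
The maximum of $G$ is about $e^{2v/\hbar}$. The next proposition shows that its negative values are far smaller. The proof distinguishes the triangle $0<x<\pi$, $|p|<(\pi-x)/2$, where a saddle point gives a positive contribution, from the rest of the plane, where $|G|$ is small.

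\begin{proposition}\label{p2}
There is a constant $K=K(\eta)$ such that, for $\hbar$ small enough,
$$
G(x,p)\ge-Ke^{\eta/\hbar}\qquad\mbox{for all }(x,p)\in\R^2 .
$$
\end{proposition}

\begin{proof}
{\it The case $x\le\delta$ or $x\ge\pi-\delta$.} By (\ref{glob}) it is enough to check that $\Cl(x_1)+\Cl(x_2)\le\eta$ for all $x_1,x_2\in[-\pi/3,5\pi/3]$ with $x_1+x_2=2x$. If $x\le0$, then $-\pi/3\le x_2\le-x_1\le\pi/3$, so that $\Cl(x_2)\le\Cl(-x_1)=-\Cl(x_1)$. If $x\ge\pi$, then $\pi/3\le2\pi-x_1\le x_2\le5\pi/3$, and the same inequality holds. For $0<x\le\delta$ and for $\pi-\delta\le x<\pi$ we use (\ref{delta}).

{\it The case $\delta\le x\le\pi-\delta$.} Since $G$ is even in $p$, we may assume that $p\ge0$. Put $\beta=\pi-x-2p$. The function
$$
\Theta(y)=\Psi(x+y)\Psi(x-y)e^{-2ipy/\hbar}
$$
is holomorphic near the strip $|\re y|\le\pi$. By (\ref{glob}), for $|t|\le\pi$ and $s\ge0$,
\begin{equation}\label{Theta}
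|\Theta(t-is)|\le K\exp\frac{\Sigma(t,s)+\beta s}{\hbar},\qquad
\Sigma(t,s)=2\sum_{k\ge1}e^{-ks}\frac{\sin kx\cos kt}{k^2}.
\end{equation}
The function $\Sigma(\cdot,s)$ is even and has mean zero on $[0,\pi]$. It is strictly decreasing there, because
$$
\partial_t\Sigma=\log|1-e^{-s+i(x-t)}|-\log|1-e^{-s+i(x+t)}|<0,\qquad 0<t<\pi .
$$
Therefore
\begin{equation}\label{signs}
\Sigma(\pm\pi,s)<0<\Sigma(0,s).
\end{equation}

We first remove the cut-off. The integrand in (\ref{WG}) vanishes for $|y|>\pi$. If $|y|\le\pi$ and $\chi(x+y)\chi(x-y)\ne1$, then
$$
|y|\ge y_0=\min\{x+\pi/3-\delta,\ 5\pi/3-\delta-x\}>0 .
$$
At one of the points $x\pm y_0$ we have $\Cl\le-v+\eta$, by (\ref{delta}). Hence $\Sigma(y,0)\le\Sigma(y_0,0)\le\eta$, and
\begin{equation}\label{nocut}
G(x,p)=\int_{-\pi}^\pi\Theta(y)\,dy+O(e^{\eta/\hbar}).
\end{equation}
The last integral is real. We move its path to the segment $\im y=-s$. By (\ref{Theta}) and (\ref{signs}), the two vertical sides contribute at most $Ks\exp(\max\{\beta,0\}s/\hbar)$.

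Choose $s_0\ge1$ with $2\sum_kk^{-2}e^{-ks_0}\le\eta/2$, and let $\beta_0=\eta/(2s_0)$. If $\beta\le\beta_0$, we take $s=s_0$. Then all three sides contribute $O(e^{\eta/\hbar})$, uniformly in $x$ and $p$.

There remains the compact set of $(x,p)$ where $\beta_0\le\beta\le\pi-x$. We have
$$
\partial_s^2\Sigma(0,s)=\frac{\sin x}{\cosh s-\cos x}>0,
$$
and $\partial_s\Sigma(0,s)$ increases from $-(\pi-x)$ to $0$ as $s$ runs over $[0,\infty)$. So there is a unique $s_*\ge0$ with $\partial_s\Sigma(0,s_*)=-\beta$, and it depends continuously on $(x,p)$. We take $s=s_*$. The function $E(y)=C(x+y)+C(x-y)-2ipy$ is holomorphic for $|\re y|<x$ and satisfies $E(-is)=\Sigma(0,s)+\beta s$. Consequently,
$$
E'(-is_*)=0,\qquad E''(-is_*)=-\partial_s^2\Sigma(0,s_*)<0 .
$$
On the horizontal side the bound (\ref{Theta}) has its only maximum at $t=0$, and for $|t|\le\delta/2$ we have $\Theta=e^{E/\hbar}(1+O(\hbar))$ by (\ref{wkb}). Laplace's method shows that this side contributes
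$$
\Big(\frac{2\pi\hbar}{\partial_s^2\Sigma(0,s_*)}\Big)^{1/2}
\exp\Big(\frac{\Sigma(0,s_*)+\beta s_*}{\hbar}\Big)(1+o(1)),
$$
uniformly on the compact set. Since $\Sigma(0,s_*)\ge c>0$, this dominates the vertical sides. Thus the integral in (\ref{nocut}) is positive for $\hbar$ small enough.
\end{proof}

\section{Negativity, distance and the lower bound for the modulus}

Let $h_0,h_1,\dots$ be the Hermite functions, with $h_0(t)=\pi^{-1/4}e^{-t^2/2}$. The Bargmann transform of $\psi=\sum c_kh_k$ is the entire function
$$
F(z)=\sum_{k\ge0}c_k\frac{z^k}{\sqrt{k!}},\qquad
\|\psi\|^2=\frac1\pi\int_{\mathbb C}|F(z)|^2e^{-|z|^2} .
$$
The multiples of Gaussian states correspond to the functions $c_0\exp(bz+az^2)$ with $|a|<1/2$. For a unit vector $\psi$, the number $d(\psi)$ is its $L_2$-distance to the set of these multiples.

\begin{theorem}\label{t1}
For $\hbar$ small enough,
\begin{equation}\label{two}
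N(\psi_\hbar)\le\exp\Big(-\frac{2v-3\eta}{\hbar}\Big),\qquad
d^2(\psi_\hbar)\ge\frac{\hbar}{18\sqrt3}\,(1+o(1)).
\end{equation}
Consequently, $\displaystyle\liminf_{\e\to0}\omega^2(\e)\log(1/\e)\ge\kappa$.
\end{theorem}

\begin{proof}
Put $k=\sqrt3/2$. We have $\Cl''(\pi/3)=-k$ and $\Cl'''(\pi/3)=1$. Consider
$$
\tilde\psi(t)=\pi^{-1/4}e^{-v/\hbar}\varphi\big(\pi/3+t\sqrt{\hbar/k}\,\big).
$$
For $|t|\le\hbar^{-1/10}$ we apply (\ref{wkb}) and Taylor's formula. For other $t$, inequality (\ref{glob}) gives $|\tilde\psi(t)|\le K\exp(-c\hbar^{-1/5})$, and the support has length $O(\hbar^{-1/2})$. Thus, in $L_2(\R)$,
\begin{equation}\label{exp}
\tilde\psi=h_0+\frac{\sqrt\hbar}{6k^{3/2}}\,t^3h_0+O(\hbar).
\end{equation}
In particular, $\|\varphi\|^2\ge c\sqrt\hbar\,e^{2v/\hbar}$.

Cauchy's estimates and (\ref{glob}) show that $|\varphi^{(m)}|\le K_me^{B/(2\hbar)}$ for all $m$, with $B$ independent of $m$. Integration by parts then gives $|G(x,p)|\le K_me^{B/\hbar}|p|^{-m}$. Fix $m\ge2$ with $(m-1)\eta\ge B$. We use this bound for $|p|>e^{\eta/\hbar}$ and Proposition \ref{p2} for the remaining $p$. As $G$ vanishes unless $x\in[-\pi/3,5\pi/3]$, we obtain $\int G^-\le Ke^{2\eta/\hbar}$. By (\ref{WG}),
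$$
N(\psi_\hbar)=\frac{1}{\pi\hbar\|\varphi\|^2}\int G^-\le K\hbar^{-3/2}e^{-(2v-2\eta)/\hbar},
$$
which implies the first inequality in (\ref{two}).

The states $\psi_\hbar$ and $\tilde\psi/\|\tilde\psi\|$ differ by a Gaussian unitary. Since $\langle t^3h_0,h_3\rangle=\sqrt3/2$, expansion (\ref{exp}) yields
$$
|\langle\tilde\psi,h_3\rangle|^2=\frac{\hbar}{48k^3}(1+o(1))=\frac{\hbar}{18\sqrt3}(1+o(1)).
$$
A multiple of a Gaussian state within $O(\sqrt\hbar)$ of $\tilde\psi$ is within $O(\sqrt\hbar)$ of $h_0$. Its first three Hermite coefficients then show that $c_0-1$, $b$ and $a$ are $O(\sqrt\hbar)$. Hence its coefficient $c_3=\sqrt6\,c_0(ab+b^3/6)$ is $O(\hbar)$. This proves the second inequality in (\ref{two}).

Finally, take $\hbar=(2v-3\eta)/\log(1/\e)$. We let $\e\to0$ and then $\eta\to0$, and note that $2v/(18\sqrt3)=\kappa$.
\end{proof}

It is instructive to compare this with the cubic phase state $\psi=h_0e^{i\tau x^3}$, $\tau>0$. With $P=p-3\tau x^2$, its Wigner function is
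$$
\frac{2}{\sqrt\pi\,(6\tau)^{1/3}}\exp\Big(-x^2+\frac1{54\tau^2}-\frac P{3\tau}\Big)\,
{\rm Ai}\Big(\frac{1-12\tau P}{(6\tau)^{4/3}}\Big).
$$
The negative values begin at $P=1/(12\tau)+O(\tau^{1/3})$. Hence $\log(1/N(\psi))\sim1/(108\tau^2)$ as $\tau\to0$, while $d^2(\psi)\sim3\tau^2/4$. The product tends to $1/144$, which is less than $\kappa/9$.

\section{Upper bound, sharp stability and shape of extremal states}

We now state that the constant of Theorem \ref{t1} cannot be exceeded by any sequence of pure states.

\begin{theorem}\label{t2}
We have $\displaystyle\limsup_{\e\to0}\omega^2(\e)\log(1/\e)\le\kappa$.
\end{theorem}

The proof occupies Section 5. Together, Theorems \ref{t1} and \ref{t2} give our main result. Its second formula is the first one read for the inverse function.

\begin{theorem}\label{t3}
Let $\kappa=v/(9\sqrt3)$. Then
$$
\lim_{\e\to0}\ \log(1/\e)\sup_{N(\psi)\le\e}d^2(\psi)=\kappa,
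$$
and
$$
\inf_{d(\psi)\ge r}N(\psi)=\exp\Big(-\frac{\kappa+o(1)}{r^2}\Big),\qquad r\to0 .
$$
\end{theorem}

The supremum and the infimum are taken over all unit vectors of $L_2(\R)$. In particular, the robust Hudson theorem of finite dimension has no analogue with a power rate: a state of Gaussian fidelity $1-r^2$ can have negativity exponentially small in $1/r^2$, and Theorem \ref{t3} gives the exact exponent. The theorem concerns one mode, and our proof does not give a rate for the $o(1)$ term.

One may ask whether the triangle of Section 2 is peculiar to our construction. It is not. For $j=1,2,3$ and $\xi\in\R^2$ put
$$
e_j=\Big(\cos\frac{2\pi j}3,\sin\frac{2\pi j}3\Big),\qquad
\alpha_j(\xi)=\frac\pi3+\Big(\frac2{\sqrt3}\Big)^{1/2}\xi\cdot e_j ,
$$
so that $\alpha_1+\alpha_2+\alpha_3=\pi$. Let $\Delta$ be the open triangle where all $\alpha_j$ are positive, and define on its closure
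\begin{equation}\label{T}
T(\xi)=v-\frac12\sum_{j=1}^3\Cl(2\alpha_j(\xi)).
\end{equation}
Thus $v-T$ is the volume of the ideal tetrahedron with dihedral angles $\alpha_1,\alpha_2,\alpha_3$.

\begin{proposition}\label{p3}
Let $N(\psi_n)\le\e_n\to0$ and $d^2(\psi_n)\log(1/\e_n)\to\kappa$. Put $\hbar_n=2v/\log(1/\e_n)$. Then, after suitable Gaussian unitaries are applied to the states $\psi_n$,
$$
\lim_{n\to\infty}\frac{\hbar_n}2\log\int_{B/\sqrt{\hbar_n}}W_{\psi_n}=-\inf_BT
$$
for every open disc $B$ with $\overline B\subset\Delta$. For every compact set $A$ disjoint from $\Delta$, the integral of $|W_{\psi_n}|$ over $A/\sqrt{\hbar_n}$ is at most $\e_n^{1+o(1)}$.
\end{proposition}

This proposition comes from the case of equality in the proof of Theorem \ref{t2}. It is proved at the end of Section 5.

\section{Proof of Theorem \ref{t2}}

\subsection{General scheme of the proof}

Let $N(\psi_n)\le\e_n\to0$, and write $L=L_n=\frac12\log(1/\e_n)$, so that $\e_n=e^{-2L}$. It suffices to find a subsequence along which $d^2(\psi_n)\log(1/\e_n)$ has a limit not exceeding $\kappa$. In Section 5.2 we express this limit through one Taylor coefficient $\gamma$. In Section 5.3 we identify $\gamma$ with a third derivative of a solution of the Monge--Amp\`ere equation. In Section 5.4 we bound this derivative.

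We will use the following consequences of Moyal's formula (Folland (1989), Chapters 1 and 4). Let $S$ be a symmetric positive definite $2\times2$ matrix with $\det S=1$, and write $S[\xi]=\xi\cdot S\xi$. For a state $\psi$ with $N(\psi)<\infty$ define
$$
Q_S^\pm(\zeta)=2\int e^{-S[\zeta-\xi]}W_\psi^\pm(\xi)\,d\xi,\qquad Q_S=Q_S^+-Q_S^- .
$$
Then $Q_S(\zeta)=|\langle\psi,g_\zeta\rangle|^2$, where $g_\zeta$ is the Gaussian state with Wigner function $\pi^{-1}e^{-S[\,\cdot\,-\zeta]}$. For $S=\Id$ we omit the index, and we have
\begin{equation}\label{barg}
Q(\zeta)=|F(z)|^2e^{-|z|^2},\qquad z=(\zeta_1-i\zeta_2)/\sqrt2 ,
\end{equation}
with $F$ the Bargmann transform of $\psi$. A Gaussian unitary reduces a general $S$ to this case, with $\zeta$ replaced by $S^{1/2}\zeta$. Also,
\begin{equation}\label{mass}
\int Q_S=2\pi,\qquad \int Q_S^-=2\pi N(\psi),\qquad 0\le Q_S^-\le2N(\psi),
\end{equation}
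and therefore $\int W_\psi^+=1+N(\psi)$.

The product $\langle\psi,g_\zeta\rangle\overline{\langle\psi,g_{\zeta'}\rangle}$ equals $2\pi$ times the scalar product of $W_\psi$ with the cross-Wigner function of $g_\zeta$ and $g_{\zeta'}$. The latter has modulus $\pi^{-1}e^{-S[\,\cdot\,-(\zeta+\zeta')/2]}$. This gives the midpoint inequality
\begin{equation}\label{mid}
\sqrt{Q_S(\zeta)Q_S(\zeta')}\le(Q_S+2Q_S^-)\Big(\frac{\zeta+\zeta'}2\Big),\qquad \zeta,\zeta'\in\R^2 .
\end{equation}

By Lemma \ref{qual} of the Appendix, $d(\psi_n)\to0$. After applying Gaussian unitaries we may assume that $\psi_n\to h_0$. The Gaussian states that are nearly closest to $\psi_n$ then have small parameters $a,b$, so that the infimum defining $d(\psi_n)$ is attained for large $n$. Applying further Gaussian unitaries, we may assume that it is attained at $h_0$. Stationarity in $b$ and $a$ shows that the Hermite coefficients $c_1,c_2$ of $\psi_n$ vanish. A constant phase and a rotation of the plane, which multiplies $c_k$ by $e^{ik\phi}$, complete the normalization:
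\begin{equation}\label{norm}
c_0=\sqrt{1-d^2(\psi_n)}\to1,\qquad c_1=c_2=0,\qquad c_3\ge0 .
\end{equation}
From now on $F$, $Q_S$, $Q_S^\pm$ and $c_k$ refer to $\psi_n$.

\subsection{Reduction to one Taylor coefficient}

\begin{lemma}\label{local}
For $n$ large enough we can write $F(\sqrt L\,w)=c_0\exp(Lf_n(w))$ for $|w|\le1/2$. The functions $f_n$ are holomorphic, uniformly bounded on $|w|\le1/4$, and
$$
f_n(w)=b_nw^3+O(|w|^4),\qquad b_n\ge0 .
$$
Moreover, $d^2(\psi_n)\log(1/\e_n)=12b_n^2+o(1)$.
\end{lemma}

\begin{proof}
Since $\psi_n\to h_0$, the Wigner functions converge uniformly. Hence, for large $n$,
\begin{equation}\label{unit}
\int_{|\xi|\le1}W_{\psi_n}^+\ge1/2 .
\end{equation}
By (\ref{mass}) and (\ref{unit}), $Q(\zeta)\ge e^{-(|\zeta|+1)^2}-2e^{-2L}>0$ for $|\zeta|\le\sqrt L$. So $F$ has no zeros in $|z|\le\sqrt{L/2}$, and $f_n$ is well defined with $f_n(0)=0$. From $Q\le1$ we get $\re f_n(w)\le|w|^2/2+o(1)$, and the Borel--Carath\'eodory inequality gives the uniform bound. By (\ref{norm}), $f_n$ vanishes to third order at $0$, and $c_3=c_0b_n\sqrt{6/L}$. It remains to prove that
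\begin{equation}\label{tail}
\sum_{k\ge4}|c_k|^2=\frac1\pi\int\Big|F(z)-c_0-\frac{c_0b_nz^3}{\sqrt L}\Big|^2e^{-|z|^2}=O(L^{-2}).
\end{equation}

Choose a small constant $r>0$ such that $|f_n(w)|\le|w|^2/8$ for $|w|\le r$, and put $\rho=r\sqrt L$. For $|z|\le\rho$ we have
$$
\Big|\frac{F(z)}{c_0}-1-\frac{b_nz^3}{\sqrt L}\Big|\le\frac KL(|z|^4+|z|^6)e^{|z|^2/8},
\qquad Q\le e^{-3|z|^2/4}.
$$
So this disc contributes $O(L^{-2})$ to (\ref{tail}). We regard $Q$ as a function of $z$ and set $m(t)=\int_{|z|>t}Q$. Inequality (\ref{mid}) with $\zeta'=0$ gives
$$
c_0^2\,Q(z)\le2Q(z/2)^2+8Q^-(z/2)^2 .
$$
We also have $\sqrt{Q(z)}\le e^{-|z|^2/2}+d(\psi_n)$, which is $o(1)$ uniformly on $|z|\ge\rho/2$. Integrating over $|z|>\rho$ and using (\ref{mass}), we find
$$
m(\rho)\le o(1)\,m(\rho/2)+O(\e_n^2)\le o(1)\,m(\rho)+O(e^{-cL}).
$$
Hence $m(\rho)=O(e^{-cL})$. The polynomial in (\ref{tail}) also has an exponentially small contribution from $|z|>\rho$. This proves (\ref{tail}), and so $d^2(\psi_n)=6b_n^2/L+o(1/L)$.
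\end{proof}

We pass to a subsequence along which $f_n\to f$ near $0$ and $b_n\to b$. Put $\gamma=2\sqrt2\,b$. Then
\begin{equation}\label{dgamma}
d^2(\psi_n)\log(1/\e_n)\to\frac32\,\gamma^2 .
\end{equation}

\subsection{The rate function and the Monge--Amp\`ere equation}

Consider the measures $\nu_n(A)=\int_{\sqrt LA}W_{\psi_n}^+$, whose total masses tend to 1. By Lemma \ref{ldp} of the Appendix, along a further subsequence they have a lower semicontinuous rate function $I:\R^2\to[0,\infty]$. By (\ref{unit}), $I(0)=0$. The same lemma shows that, for every $S$ and locally uniformly in $a\in\R^2$,
\begin{equation}\label{J}
-\frac1{2L}\log Q_S^+(\sqrt L\,a)\to J_S(a)=\min_\xi\Big\{I(\xi)+\frac12S[a-\xi]\Big\}.
\end{equation}
The function $J_S$ is continuous. Put $V_S=\{J_S<1\}$. Since $Q_S^-\le2e^{-2L}$, on compact subsets of $V_S$ we have $Q_S>0$ for large $n$, and (\ref{J}) holds with $Q_S$ in place of $Q_S^+$. In particular, for $a$ near $0$,
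\begin{equation}\label{J0}
J_{\Id}(a)=\frac{|a|^2}4-\re f\Big(\frac{a_1-ia_2}{\sqrt2}\Big).
\end{equation}

\begin{lemma}\label{JS}
The set $\{I<1\}$ is bounded, and every $V_S$ is bounded and convex. In the coordinates $S^{1/2}a$ the function $J_S$ is real analytic on $V_S$, and at each point the eigenvalues of its Hessian are $\lambda$ and $1-\lambda$ for some $0<\lambda<1$.
\end{lemma}

\begin{proof}
For $a,a'\in V_S$, inequality (\ref{mid}) gives in the limit
$$
\min\Big\{J_S\Big(\frac{a+a'}2\Big),1\Big\}\le\frac{J_S(a)+J_S(a')}2<1 .
$$
So the open set $V_S$ is convex, and $J_S$ is convex on it. By (\ref{J0}), $J_{\Id}$ has a strict local minimum at $0$. By convexity it grows at least linearly on $V_{\Id}$, so that $V_{\Id}$ is bounded. As $J_{\Id}\le I$, the set $\{I<1\}$ is bounded. By (\ref{J}), so is every $V_S$.

We now work in the coordinates $S^{1/2}a$, in which $S$ becomes $\Id$. By (\ref{barg}), $J_S-|a|^2/4$ is a locally uniform limit of harmonic functions on $V_S$, and hence is harmonic. The eigenvalues of $D^2J_S$ are therefore $1/2\pm|\phi|$, where $\phi$ is holomorphic on $V_S$. Convexity gives $|\phi|\le1/2$. If equality held at some point, $\phi$ would be constant, and $J_S$ would be affine on all chords of $V_S$ in some direction. This is impossible, since $J_S=1$ at both ends of such a chord and $J_S<1$ inside.
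\end{proof}

A single matrix $S$ carries information only on a part of $\{I<1\}$. The next lemma reaches the rest by squeezing in the direction of the gradient.

\begin{lemma}\label{reg}
Let $I(\xi_0)<1$, $\theta\in\R^2$ and $\sigma>0$. Suppose that
\begin{equation}\label{supp}
I(\xi)\ge I(\xi_0)+\theta\cdot(\xi-\xi_0)
\end{equation}
for all $\xi$ with $I(\xi)\le I(\xi_0)+\sigma$. Then we have the following.
\begin{enumerate}
\item Inequality (\ref{supp}) holds, and is strict, for every $\xi\ne\xi_0$ with $I(\xi)<1$.
\item Near $\xi_0$ the function $I$ is real analytic, $D^2I>0$ and $\det D^2I=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I(\xi_1)<1$. Choose $S$ having $\theta$ as an eigenvector with a large eigenvalue (any $S$ if $\theta=0$), so that
$$
\tau=\tfrac12S^{-1}[\theta]<\min\{\sigma,\ 1-I(\xi_0),\ 1-I(\xi_1)\}.
$$
Put $a_j=\xi_j+S^{-1}\theta$, $j=0,1$. Then $J_S(a_j)\le I(\xi_j)+\tau<1$, so that $a_j\in V_S$. Any minimizer $\xi$ in (\ref{J}) for $a=a_0$ satisfies $I(\xi)\le I(\xi_0)+\tau$. Hence (\ref{supp}) applies to it, and
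$$
J_S(a_0)=I(\xi)+\tfrac12S[a_0-\xi]\ge I(\xi_0)+\tau+\tfrac12S[\xi-\xi_0].
$$
Thus the minimizer is $\xi_0$, and $J_S(a_0)=I(\xi_0)+\tau$.

If $a\in V_S$ and $\xi$ is a minimizer in (\ref{J}), then $J_S-\frac12S[\,\cdot\,-\xi]$ has a maximum at $a$. So the minimizer is
$$
\Pi(a)=a-S^{-1}\nabla J_S(a).
$$
In particular, $\nabla J_S(a_0)=\theta$. By Lemma \ref{JS}, $J_S$ is strictly convex on $V_S$. For $\xi_1\ne\xi_0$ we get
$$
I(\xi_1)+\tau\ge J_S(a_1)>I(\xi_0)+\tau+\theta\cdot(\xi_1-\xi_0),
$$
which is assertion 1.

For assertion 2 we use the coordinates of Lemma \ref{JS}, which do not change determinants. The matrix $D\Pi=\Id-D^2J_S$ is invertible. So $\Pi$ is an analytic diffeomorphism from a neighbourhood of $a_0$ onto a neighbourhood of $\xi_0$. The identity $I(\Pi(a))=J_S(a)-|\nabla J_S(a)|^2/2$ shows that $I$ is analytic there. Since $\Pi(a)$ is a minimizer, $\nabla I(\Pi(a))=\nabla J_S(a)$. Therefore
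$$
D^2I=D^2J_S\,(\Id-D^2J_S)^{-1}.
$$
The eigenvalues of this matrix are $\lambda/(1-\lambda)$ and $(1-\lambda)/\lambda$.
\end{proof}

\begin{lemma}\label{props}
Put $\Omega=\{I<1\}$. The function $I$ has the following properties.
\begin{enumerate}
\item The set $\Omega$ is convex and $I$ is convex on it.
\item If the restriction of $I$ to $\Omega$ has a supporting affine function at $\xi\in\Omega$, then $\xi\in\inte\Omega$, and near $\xi$ the function $I$ is real analytic with $D^2I>0$ and $\det D^2I=1$. This applies, in particular, to every $\xi\in\inte\Omega$.
\item As $\xi\to0$, \ $I(\xi)=\frac12|\xi|^2-\gamma(\xi_1^3-3\xi_1\xi_2^2)+O(|\xi|^4)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion 2 follows from Lemma \ref{reg} and assertion 1.

To prove assertion 3, apply Lemma \ref{reg} and its proof with $\xi_0=\theta=0$ and $S=\Id$. By (\ref{J0}) we get $\nabla I(0)=0$, $D^2I(0)=\Id$ and $\Pi(a)=a/2+O(|a|^2)$. If $I_3$ denotes the cubic term of $I$, then
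$$
J_{\Id}(a)=I(\Pi(a))+\tfrac12|a-\Pi(a)|^2=\tfrac14|a|^2+I_3(a/2)+O(|a|^4).
$$
Comparison with (\ref{J0}) gives $I_3(\xi)=-2\sqrt2\,b\,\re(\xi_1-i\xi_2)^3$, as required.

We turn to assertion 1. Fix $0<H<1$. The set $A=\{I\le H\}$ is compact, and by assertion 3 it contains a neighbourhood of $0$. Let $P$ be its convex hull, and let $\check I:P\to[0,H]$ be the convex envelope of the restriction of $I$ to $A$. By Carath\'eodory's theorem and lower semicontinuity, every $\xi\in P$ is a finite convex combination $\sum t_j\xi^j$ with $t_j>0$, $\xi^j\in A$ and $\check I(\xi)=\sum t_jI(\xi^j)$.

Suppose that $\xi\in\inte P$ and $\check I(\xi)<H$. A supporting affine function of $\check I$ at $\xi$ lies below $I$ on $A$ and touches $I$ at every $\xi^j$. At one of these points $I<H$, so that Lemma \ref{reg} applies there. By its first assertion all the $\xi^j$ coincide. Thus $I(\xi)=\check I(\xi)$.

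Now let $\xi$ be any point of $P$ with $\check I(\xi)<H$. For $0\le t<1$ we have $t\xi\in\inte P$ and $\check I(t\xi)\le t\check I(\xi)$. Hence $I(t\xi)\le\check I(\xi)$, and $I(\xi)\le\check I(\xi)$ by lower semicontinuity. Applying this to a convex combination of two points of $\{I<H\}$, we see that this set is convex and that $I$ is convex on it. It remains to let $H\to1$.
\end{proof}

\subsection{Comparison with the triangle}

The properties of the function (\ref{T}) are collected in Lemma \ref{tri} of the Appendix. Its cubic coefficient $\gamma_0$ satisfies $\gamma_0^2=2/(27\sqrt3)$.

\begin{lemma}\label{comp}
Let $I:\R^2\to[0,\infty]$ be a lower semicontinuous function with the three properties of Lemma \ref{props}, where $\gamma\ge0$. Then $\gamma^2\le\gamma_0^2v$. If equality holds, then $\Omega=\Delta/\sqrt v$ and $I(\xi)=T(\sqrt v\,\xi)/v$ on $\Omega$.
\end{lemma}

\begin{proof}
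Assume that $\gamma^2\ge\gamma_0^2v$, and put $\lambda=\gamma_0/\gamma$ and $H=\lambda^2v\le1$. Define $T_*(\xi)=\lambda^2T(\xi/\lambda)$ on the closure of $\Delta_*=\lambda\Delta$. This function solves $\det D^2T_*=1$, equals $H$ on $\partial\Delta_*$, and has the same Taylor polynomial of degree three at $0$ as $I$. We will use repeatedly that, for $\xi\in\Omega$ and $0\le t<1$,
\begin{equation}\label{star}
t\xi\in\inte\Omega,\qquad I(t\xi)\le I(\xi).
\end{equation}

On the open convex set $D=\Delta_*\cap\inte\Omega$ the analytic function $u=I-T_*$ satisfies
$$
{\rm tr}(M\,D^2u)=2(\det D^2I-\det D^2T_*)=0,
$$
where $M$ is the cofactor matrix of $D^2I+D^2T_*$. This is a linear elliptic equation with $M(0)=2\Id$, and the strong maximum principle holds for it. In Steps 1--3 we suppose that $u\not\equiv0$ and derive a contradiction.

{\it Step 1: the set $\{\xi\in D:u<0\}$ has at least four components.} The lowest homogeneous term of $u$ at $0$ is a harmonic polynomial of degree $m\ge4$. So there are $2m$ short segments issuing from $0$ on which, apart from the origin, $u$ is alternately negative and positive. Suppose that two negative segments lie in the same component. Then there is a simple closed polygon in $D$ which passes through $0$ along these two segments and on which $u\le0$. Its interior lies in $D$, so that $u\le0$ there by the maximum principle. But near $0$ this interior is one of the two sectors bounded by the two segments, and each sector contains a positive segment. Hence the $m$ negative segments lie in different components.

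{\it Step 2: each component reaches $\partial\Delta_*$.} Let $Z$ be a component, let $-\sigma=\inf_Zu<0$, and let $\xi\in\overline D$ be the limit of a minimizing sequence. By lower semicontinuity,
\begin{equation}\label{low}
I(\xi)\le T_*(\xi)-\sigma<H,
\end{equation}
so that $\xi\in\Omega$. Choose an open disc $B$ centred at $\xi$ such that $|T_*-T_*(\xi)|<\sigma/4$ on $B\cap\Delta_*$. The set
$$
E=\{\xi'\in D\cap B:\ I(\xi')<T_*(\xi)-\sigma/2\}
$$
is convex, $u<0$ on it, and it contains the tail of the minimizing sequence. Thus $E\subset Z$. This has two consequences. First, by (\ref{star}) and (\ref{low}),
\begin{equation}\label{inZ}
t\xi\in Z\quad\mbox{for $t<1$ close to 1.}
\end{equation}
Second, $u\ge-\sigma$ on $D\cap B$, since $u\ge-3\sigma/4$ on $(D\cap B)\setminus E$.

Suppose that $\xi\in\Delta_*$. By (\ref{low}) and the convexity of $T_*$,
$$
I(\xi')\ge T_*(\xi')-\sigma\ge I(\xi)+\nabla T_*(\xi)\cdot(\xi'-\xi),\qquad \xi'\in D\cap B .
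$$
The open segment from $\xi$ to any point of $\inte\Omega$ begins in $D\cap B$. So the inequality between the extreme terms extends to $\inte\Omega$ by convexity, and then to $\Omega$ by (\ref{star}). Property 2 gives $\xi\in D$. Hence $\xi\in E\subset Z$ is an interior minimum point of $u$, and $u\equiv-\sigma$ near $\xi$. By analyticity $u\equiv-\sigma$ on $D$, which contradicts $u(0)=0$. Therefore $\xi\in\partial\Delta_*$.

{\it Step 3: there are at most three components.} Otherwise two components $Z\ne Z'$ have their points $\xi,\xi'$ on the same closed side of $\Delta_*$. By (\ref{low}) and convexity, $I\le H'$ on the segment $[\xi,\xi']$ for some $H'<H$. For $t<1$ close to 1, the segment $[t\xi,t\xi']$ lies in $D$, and on it $I\le H'<T_*$. By (\ref{inZ}) this segment joins $Z$ to $Z'$ within $\{u<0\}$, which is impossible. This contradicts Step 1, and so $I=T_*$ on $D$.

{\it Step 4: conclusion.} Let $\xi\in\partial D$ be such that $T_*(\xi)<1$ and $\nabla T_*(t\xi)$ remains bounded as $t\uparrow1$. Then $I(\xi)\le T_*(\xi)<1$, and a limit of the tangent planes of $I$ at the points $t\xi$ supports $I$ at $\xi$. By property 2, $\xi\in\inte\Omega$ and $I$ is analytic near $\xi$. It follows that $\partial D$ does not meet $\Delta_*$, i.e.\ $D=\Delta_*$.

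If $H<1$, the same argument applies to a vertex $\xi$ of $\Delta_*$, by Lemma \ref{tri}. But $D^2I(t\xi)=D^2T_*(t\xi)$ is unbounded as $t\uparrow1$, so that $I$ cannot be analytic near $\xi$. Hence $H=1$, which means that $\gamma^2=\gamma_0^2v$ and $\lambda=1/\sqrt v$. Finally, $I$ tends to 1 as one approaches $\partial\Delta_*$ from inside, and (\ref{star}) gives $\Omega=\Delta_*$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{t2}]
By (\ref{dgamma}) and Lemmas \ref{props} and \ref{comp}, along the chosen subsequence
$$
\lim d^2(\psi_n)\log(1/\e_n)=\frac32\gamma^2\le\frac32\cdot\frac{2v}{27\sqrt3}=\kappa .
$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{p3}]
Normalize the states as in (\ref{norm}). Every subsequence has a further subsequence to which Sections 5.2 and 5.3 apply, and by (\ref{dgamma}) equality holds in Lemma \ref{comp}. Thus $I(\xi)=T(\sqrt v\,\xi)/v<1$ on $\Delta/\sqrt v$, and $I\ge1$ elsewhere. Since $L=v/\hbar_n$, inequalities (\ref{ld}) give both assertions for $W_{\psi_n}^+$. The negative part has total mass at most $\e_n=e^{-2L}$ and does not affect them.
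\end{proof}

\section{Appendix}

The first lemma relies on the following published results, which we state in the form that we need.
\begin{itemize}
\item[(a)] Let $q_n$ be probability densities on $\R^2$. Let $q_n'$ be measurable functions such that $q_n'((\xi+\xi')/2)\ge\sqrt{q_n(\xi)q_n(\xi')}$ for all $\xi,\xi'$, and $\int q_n'\to1$. Then there are log-concave probability densities $\ell_n$ with $\|q_n-\ell_n\|_1\to0$ (B\"or\"oczky, Figalli and Ramos (2024), Theorem 1.6).
\item[(b)] Log-concave probability measures that give mass at least $4/5$ to a fixed disc form a tight family. A weak limit of such measures is either carried by a line or has a density (Borell (1974)).
\item[(c)] If log-concave probability densities converge weakly to a density, then they converge in $L_1$ (Cule and Samworth (2010), Proposition 2).
\end{itemize}

\begin{lemma}\label{qual}
If $N(\psi_n)\to0$, then $d(\psi_n)\to0$.
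\end{lemma}

\begin{proof}
We may pass to subsequences. Let $\mu_n$ be the probability measure with density proportional to $W_{\psi_n}^+$. This density is bounded, so the areas of the ellipses of $\mu_n$-measure at least $9/10$ have a positive infimum. Choose such an ellipse whose area is at most twice the infimum. After a Gaussian unitary it is the disc of radius $\rho_n$ centred at $0$.

Put $q_n=Q/(2\pi)$. By (\ref{mass}), this probability density is within $o(1)$ in $L_1$ of the convolution of $\mu_n$ with a fixed Gaussian density. By (\ref{mass}), (\ref{mid}) and (a), it is also within $o(1)$ of a log-concave density $\ell_n$.

Suppose that $\rho_n\to\infty$, and shrink the plane by the factor $\rho_n$. By (b), along a subsequence the images of $\ell_n$, $q_n$ and $\mu_n$ have a common weak limit. If this limit were carried by a line, it would give mass greater than $9/10$ to an open ellipse of area less than $\pi/2$. This contradicts the choice of $\rho_n$. So the limit has a density, and by (c) the images of $q_n$ converge in $L_1$. By continuity of translations in $L_1$,
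$$
\sup_{|\xi|\le1}\|q_n(\cdot+\xi)-q_n\|_1\to0 .
$$
By Fubini's theorem there are points $\zeta_n$ with $q_n(\zeta_n)>0$ and
$$
\int_{|\xi|\le1}\Big|\frac{q_n(\zeta_n+\xi)}{q_n(\zeta_n)}-1\Big|\,d\xi\to0 .
$$
Translating $\zeta_n$ to the origin and using (\ref{barg}), we obtain entire functions $F_n$ such that $|F_n(z)|^2\to e^{|z|^2}$ in $L_1$ of a disc. They form a normal family there, and a limit function satisfies $\log|F(z)|=|z|^2/2$. This is impossible, since $\log|F|$ is harmonic.

Thus $\rho_n$ is bounded. By (b) the densities $\ell_n$ are tight, and hence so are the densities $q_n$. Along a subsequence the Bargmann transforms of $\psi_n$ converge locally uniformly, and by tightness $\psi_n\to\psi$ in $L_2(\R)$. Then $W_{\psi_n}\to W_\psi$ uniformly, so that $N(\psi)=0$. By Hudson's theorem $\psi\in\G$.
\end{proof}

The next lemma is a standard compactness result for large deviations (cf.\ Dembo and Zeitouni (1998), Chapter 4).

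\begin{lemma}\label{ldp}
Let $\nu_n$ be positive measures on $\R^2$ with total masses tending to 1, and let $L=L_n\to\infty$. There is a lower semicontinuous function $I:\R^2\to[0,\infty]$ such that, along a subsequence,
\begin{equation}\label{ld}
\liminf\frac{\log\nu_n(O)}{2L}\ge-\inf_OI,\qquad
\limsup\frac{\log\nu_n(A)}{2L}\le-\inf_AI
\end{equation}
for all open sets $O$ and compact sets $A$. If $I\not\equiv\infty$, then for every positive definite $S$, locally uniformly in $a$,
$$
-\frac1{2L}\log\int e^{-LS[a-\xi]}\,\nu_n(d\xi)\to\min_\xi\Big\{I(\xi)+\frac12S[a-\xi]\Big\}.
$$
\end{lemma}

\begin{proof}
By a diagonal argument we may assume that $l(B)=\lim(-\log\nu_n(B))/(2L)$ exists in $[0,\infty]$ for every open disc $B$ with rational centre and radius. Put $I(\xi)=\sup_{B\ni\xi}l(B)$. The sets $\{I>t\}$ are unions of discs, and so are open. The first inequality in (\ref{ld}) follows by taking $\xi\in B\subset O$. The second follows by covering $A$ with finitely many discs on which $l(B)>t$, for any $t<\inf_AI$.

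To bound the integral from below, restrict it to a small disc around a minimizer. To bound it from above, cover a large disc with finitely many small closed discs, and use the total mass outside. This gives pointwise convergence. The convergence is locally uniform because the left-hand side minus $S[a]/2$ is concave in $a$.
\end{proof}

\begin{lemma}\label{tri}
The function $T$ defined by (\ref{T}) is continuous on $\overline\Delta$ and equals $v$ on $\partial\Delta$. In $\Delta$ it is real analytic, $T<v$, $D^2T>0$ and $\det D^2T=1$. As $\xi\to0$,
$$
T(\xi)=\frac12|\xi|^2-\gamma_0(\xi_1^3-3\xi_1\xi_2^2)+O(|\xi|^4),\qquad
\gamma_0=\frac16\Big(\frac2{\sqrt3}\Big)^{3/2}.
$$
Along the segment from $0$ to a vertex, $\nabla T$ is bounded and $D^2T$ is unbounded.
\end{lemma}

\begin{proof}
On $\partial\Delta$ one angle vanishes and the other two add up to $\pi$, so that $T=v$. The identity $\Cl(2x)=2\Cl(x)-2\Cl(\pi-x)$ at $x=\pi/3$ gives $T(0)=0$. Next,
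$$
\nabla T=\Big(\frac2{\sqrt3}\Big)^{1/2}\sum_j\log(2\sin\alpha_j)\,e_j,\qquad
D^2T=\frac2{\sqrt3}\sum_j\cot\alpha_j\ e_je_j^\top .
$$
Hence $\det D^2T=\sum_{i<j}\cot\alpha_i\cot\alpha_j=1$, because the angles add up to $\pi$. We have $\nabla T(0)=0$ and $D^2T(0)=\Id$. By continuity $D^2T>0$ in $\Delta$, and therefore $T<v$ there. The cubic term of $T$ is $-\frac29\sum_j(\alpha_j-\pi/3)^3$, and $\sum_j(\xi\cdot e_j)^3=\frac34(\xi_1^3-3\xi_1\xi_2^2)$. This gives $\gamma_0$.

On the segment leading to a vertex we have, say, $\alpha_1=\alpha_2=\alpha\downarrow0$ and $\alpha_3=\pi-2\alpha$. Then $\nabla T$ is a constant multiple of $\log(2\cos\alpha)\,e_3$, whereas the second derivative in the direction orthogonal to $e_3$ equals $\sqrt3\cot\alpha$.
\end{proof}

\section*{References}
{\footnotesize
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}
\item Albarelli, F., Genoni, M.G., Paris, M.G.A. and Ferraro, A. (2018). Resource theory of quantum non-Gaussianity and Wigner negativity. {\it Phys. Rev. A} {\bf 98}, 052350.
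\item Andersen, J.E. and Kashaev, R. (2014). A TQFT from quantum Teichm\"uller theory. {\it Comm. Math. Phys.} {\bf 330}, 887--934.
\item Arnhem, M., Crescimanna, V., Patera, G. and De Bi\`evre, S. (2026). Tradeoff between Wigner negativity and decoherence time for cubic Gaussian states. arXiv:2610.10073.
\item Bobenko, A., Pinkall, U. and Springborn, B. (2015). Discrete conformal maps and ideal hyperbolic polyhedra. {\it Geom. Topol.} {\bf 19}, 2155--2215.
\item Borell, C. (1974). Convex measures on locally convex spaces. {\it Ark. Mat.} {\bf 12}, 239--252.
\item B\"or\"oczky, K.J., Figalli, A. and Ramos, J.P.G. (2024). A quantitative stability result for the Pr\'ekopa--Leindler inequality for arbitrary measurable functions. {\it Ann. Inst. H. Poincar\'e C} {\bf 41}. arXiv:2201.11564.
\item Bri\"et, J., Castro-Silva, D., Walter, M. and Witteveen, F. (2026). Testing bosonic and fermionic Gaussian states with a constant number of copies. arXiv:2610.06794.
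\item Calabi, E. (1958). Improper affine hyperspheres of convex type and a generalization of a theorem by K.~J\"orgens. {\it Michigan Math. J.} {\bf 5}, 105--126.
\item Cule, M. and Samworth, R. (2010). Theoretical properties of the log-concave maximum likelihood estimator of a multidimensional density. {\it Electron. J. Stat.} {\bf 4}, 254--270.
\item Dembo, A. and Zeitouni, O. (1998). {\it Large Deviations Techniques and Applications}, 2nd ed. Springer.
\item Faddeev, L.D. and Kashaev, R.M. (1994). Quantum dilogarithm. {\it Modern Phys. Lett. A} {\bf 9}, 427--434.
\item Finn, R. and Osserman, R. (1964). On the Gauss curvature of non-parametric minimal surfaces. {\it J. Analyse Math.} {\bf 12}, 351--364.
\item Folland, G.B. (1989). {\it Harmonic Analysis in Phase Space}. Princeton University Press.
\item Girardi, F., Witteveen, F., Mele, F.A., Bittel, L., Oliviero, S.F.E., Gross, D. and Walter, M. (2025). Is it Gaussian? Testing bosonic quantum states. arXiv:2510.07305.
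\item Gr\"ochenig, K. (2001). {\it Foundations of Time-Frequency Analysis}. Birkh\"auser.
\item Gross, D. (2006). Hudson's theorem for finite-dimensional quantum systems. {\it J. Math. Phys.} {\bf 47}, 122107.
\item Gross, D., Nezami, S. and Walter, M. (2021). Schur--Weyl duality for the Clifford group with applications: property testing, a robust Hudson theorem, and de Finetti representations. {\it Comm. Math. Phys.} {\bf 385}, 1325--1393.
\item Hudson, R.L. (1974). When is the Wigner quasi-probability density non-negative? {\it Rep. Math. Phys.} {\bf 6}, 249--252.
\item J\"orgens, K. (1954). \"Uber die L\"osungen der Differentialgleichung $rt-s^2=1$. {\it Math. Ann.} {\bf 127}, 130--134.
\item Kenfack, A. and \.Zyczkowski, K. (2004). Negativity of the Wigner function as an indicator of non-classicality. {\it J. Opt. B} {\bf 6}, 396--404.
\item Kenyon, R., Okounkov, A. and Sheffield, S. (2006). Dimers and amoebae. {\it Ann. of Math.} {\bf 163}, 1019--1056.
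\item Mandilara, A., Karpov, E. and Cerf, N.J. (2009). Extending Hudson's theorem to mixed quantum states. {\it Phys. Rev. A} {\bf 79}, 062302.
\item Mari, A. and Eisert, J. (2012). Positive Wigner functions render classical simulation of quantum computation efficient. {\it Phys. Rev. Lett.} {\bf 109}, 230503.
\item Milnor, J. (1982). Hyperbolic geometry: the first 150 years. {\it Bull. Amer. Math. Soc.} {\bf 6}, 9--24.
\item Santiago Arellano, J.R. (2026). Convex functions with symplectic Hessian. arXiv:2608.23236.
\item Sapogov, N.A. (1951). The stability problem for a theorem of Cram\'er. {\it Izv. Akad. Nauk SSSR Ser. Mat.} {\bf 15}, 205--218.
\item Soto, F. and Claverie, P. (1983). When is the Wigner function of multidimensional systems nonnegative? {\it J. Math. Phys.} {\bf 24}, 97--100.
\end{list}}

\end{document}
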